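\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{Gthm}[prop]{Gompf's Theorem}
\newtheorem{Mainthm}[prop]{Main Theorem}
\newtheorem{questions}[prop]{Questions}
\theoremstyle{definition}
\newtheorem{examples}[prop]{Examples}
\def\ep{\varepsilon}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Levi{{\mathcal L}}
\def\Int{\operatorname{int}}
\def\cl{\operatorname{cl}}
\def\Hess{\operatorname{Hess}}
\begin{document}

\title[Rationally convex and Weinstein handlebodies]
{Rationally convex and Weinstein handlebodies by topological isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every compact, collared, topologically embedded handlebody in $\C^2$
with indices $\le 2$ is ambiently isotopic to a rationally convex set.
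In any symplectic 4-manifold, the interior of such a handlebody can be
made Weinstein by a topological isotopy exactly when the symplectic
class vanishes on it.
\end{abstract}
\maketitle

\section{Introduction}

Holomorphic convexity is severely constrained by the smooth topology of
4-manifolds. Gompf discovered that the constraints special to this
dimension disappear if an open set may be moved by homeomorphisms. He
ended his paper \cite{G1} by asking whether the same happens for
symplectic convexity. In $\C^2$ this is closely tied to rational
convexity, the property that allows holomorphic functions to be
approximated by rational ones. Both notions are known to be more rigid
than the Stein condition in the smooth category. We show that
topologically they are just as flexible, apart from one evident
cohomological obstruction (Theorem~\ref{Main}). The new ingredient is a
way of changing the symplectic action of a Lagrangian double point by
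any amount, without creating more double points. As an application, we
find rationally convex topological 2-spheres in $\C^2$, on which every
continuous function is a uniform limit of rational functions.

\section{Convex domains and how to obtain them}

A compact set in $\C^n$ is {\em rationally convex} if its complement is a
union of algebraic hypersurfaces. By the Oka--Weil Theorem, a function
holomorphic near such a set is a uniform limit on it of rational
functions with poles off the set. We call an open set {\em rationally
convex} if it is Stein and each of its compact subsets lies in a
rationally convex compact subset.

A {\em domain} will be a smooth, compact, codimension-0 submanifold, not
necessarily connected. We write $d^c\varphi=-d\varphi\circ J$ and
abbreviate ``plurisubharmonic'' to ``psh.'' A domain $W$ in a K\"ahler
surface $(X,\omega)$ will be called {\em K\"ahler convex} if it is a
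regular sublevel set of a function $\varphi$ defined near $W$, where
$dd^c\varphi$ is the restriction of a K\"ahler form $\omega+dd^cu$ on $X$
and $u$ has compact support. By work of Duval--Sibony \cite{DS} and
Nemirovski \cite{N}, K\"ahler convex domains in $\C^2$ are rationally
convex. (See \cite{CE2}, Criterion~3.1.)

In a symplectic manifold, each primitive $\lambda$ of $\omega$ has a
{\em Liouville field} $Z$, given by $\iota_Z\omega=\lambda$. A domain is
{\em Weinstein} if it carries a Liouville field for the ambient form
that points out along the boundary and is gradient-like for a Morse
function. After a change in a collar, the boundary is a level set of the
function. An open set $U$ is {\em Weinstein} if it carries a Liouville
field that is gradient-like for a proper Morse function
$U\to[0,\infty)$. Since $U$ may have finite volume, we do not require
the field to be complete.

By a {\em 2-handlebody} we mean a locally finite 4-dimensional
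handlebody with all indices $\le2$, whose handles of each index are
disjointly attached to those of lower index. A topologically embedded
2-handlebody $H\subset X$ is {\em collared} if the embedding extends over
$H\cup(\partial H\times[0,1))$. The image of the extension is an open
set, always denoted by $V$. As in \cite{G1}, a {\em thickening} of a
topologically embedded 2-complex $K$ is a neighborhood homeomorphic to
the interior of a 2-handlebody with core $K$, and $K$ is {\em tame} if it
has one.

\begin{Gthm}\label{Gompf}
{\rm \cite{G1}, \cite{G2}.}
A tame 2-complex in a complex surface acquires a Stein thickening after
an arbitrarily small topological ambient isotopy. A properly embedded,
collared 2-handlebody is topologically ambiently isotopic to one with
Stein interior.
\end{Gthm}

\noindent
The first sentence is the main theorem of \cite{G1}. The second comes
from the later paper \cite{G2}, which also constructs uncountable systems
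of Stein neighborhoods. Both are proved with totally real handles, which
give no control of a symplectic form or of rational hulls.

\begin{questions}\label{Q}
{\rm (a)} In a symplectic 4-manifold, does Theorem~\ref{Gompf} hold with
``Weinstein'' in place of ``Stein''?

{\rm (b)} In $\C^2$, can the resulting sets be made rationally convex?
\end{questions}

\noindent
Part (a) is the question from the last paragraph of \cite{G1}. The analog
of (b) in $\C^n$, $n\ge3$, was settled by Cieliebak and Eliashberg
\cite{CE2}: A domain is smoothly isotopic to a rationally convex one if
and only if it is a handlebody with indices $\le n$. Their proof rests on
the Lagrangian caps of Eliashberg and Murphy \cite{EMu}, which are
unavailable for $n=2$. Indeed, Nemirovski and Siegel \cite{NS} found
strictly pseudoconvex disk bundles in $\C^2$ with no strictly
pseudoconvex, rationally convex embedding. Nemirovski, Reppekus and
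Shcherbina (\cite{NRS}, Theorem~5.14) showed that there are strictly
pseudoconvex domains in $\C^2$ that are not even $C^1$ diffeomorphic to
rationally convex sets there. On the symplectic side, Mark and Tosun
\cite{MT} proved that no Brieskorn homology sphere has a contact type
embedding in $\R^4$. Our theorem says that none of these obstructions
survives the passage to $C^0$.

\begin{Mainthm}\label{Main}
Let $H$ be a collared 2-handlebody in a symplectic 4-manifold
$(X,\omega)$, with $[\omega]|H=0$. Interpret ``convex'' in one of two
ways:
\begin{itemize}
\item[(a)] as Weinstein, or
\item[(b)] as K\"ahler convex, if $X$ is complex and $\omega$ is K\"ahler.
\end{itemize}
Then there is a topological ambient isotopy of $V$ whose final map $g$
has the following properties.
\begin{itemize}
\item[(i)] $g(\Int H)=\bigcup\Int W_n$ for convex domains
$W_1\subset W_2\subset\cdots$. This open set is Weinstein in case
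{\rm (a)} and Stein in case {\rm (b)}.
\item[(ii)] If $H$ is compact, then $g(H)$ is the intersection of a
decreasing sequence of convex domains.
\item[(iii)] Outside a closed, totally disconnected subset of
$g(\partial H)$, the set $g(H)$ locally coincides with $W_n$ for large
$n$. Thus its boundary is smooth there, and of contact type or strictly
pseudoconvex, respectively.
\end{itemize}
The isotopy is a composite of three, supported in preassigned
neighborhoods of the 0-, 1- and 2-handles. In particular, it extends over
$X$ when $H$ is compact.
\end{Mainthm}

\noindent
The hypothesis on $[\omega]$ is necessary for (i), since $\omega$ is
exact on every convex domain. It is automatic in $\C^2$. We do not claim
that a single isotopy serves for both (a) and (b).

\begin{cor}\label{sets}
{\rm (a)} Every compact, collared 2-handlebody in $\C^2$ is topologically
ambiently isotopic to a rationally convex one.

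{\rm (b)} An open set $U\subset\C^2$ is topologically isotopic to a
rationally convex open set if and only if it is homeomorphic to a
2-handlebody interior.

{\rm (c)} An open set $U$ in a symplectic 4-manifold is topologically
isotopic to a Weinstein open set if and only if it is homeomorphic to a
2-handlebody interior and $\omega|U$ is exact.
\end{cor}

\noindent
Part (a) holds because rational convexity passes to intersections. In (b)
and (c) the isotopy is through embeddings. We first push the handlebody
into its own interior along a collar, as in \cite{G2}, and then apply the
theorem. The converses come from the usual bound on Morse indices.

\begin{cor}\label{complexes}
Let $K$ be a tame 2-complex in a symplectic 4-manifold, with
$[\omega]|K=0$. After an arbitrarily small topological ambient isotopy,
$K$ has a Weinstein thickening inside a preassigned neighborhood. In
$\C^2$ one can instead obtain a rationally convex thickening.
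\end{cor}

\noindent
To see this, subdivide $K$ as in Section~6 of \cite{G1}, obtaining a thin
thickening $\Int H$ with $H$ collared and all handles small. The isotopy
of Theorem~\ref{Main} is then small. (For infinite $K$, let the sizes of
the handles decay toward the frontier of the original thickening, so that
the isotopy extends by the identity.) Iteration gives a statement about
$K$ itself.

\begin{thm}\label{approx}
After an arbitrarily small topological ambient isotopy, a tame, finite
2-complex $K\subset\C^2$ becomes rationally convex, and every continuous
function on it becomes a uniform limit of rational functions with poles
off $K$.
\end{thm}

\begin{examples}
(a) No smooth 2-sphere in $\C^2$ is rationally convex. Otherwise it would
be homologically essential in some Stein neighborhood, and have square
zero, contrary to \cite{LM}. By Theorem~\ref{approx}, however, every
smooth 2-knot is topologically isotopic to a rationally convex sphere.
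Shafikov and Sukhov \cite{SS} showed that every closed surface other than
$S^2$ and $\R{\mathbb P}^2$ has two smooth functions whose rational
combinations are dense in the continuous functions. If the two functions
are only required to be continuous, we see that there are no exceptions.

(b) The Brieskorn sphere $\Sigma(2,5,7)$ bounds a Mazur manifold, which
is a contractible 2-handlebody embedding in $\R^4$. In contrast with
\cite{MT}, this manifold has a rationally convex topological embedding in
$\C^2$. It also has one with Weinstein interior, whose boundary is of
contact type off a compact, totally disconnected set. Similarly, the
exceptional disk bundles of \cite{NS} have rationally convex topological
embeddings.
\end{examples}

Section~3 shows how to enlarge a convex domain along an exact isotropic
submanifold, and Section~4 provides the Lagrangian surfaces to which this
will be applied. Section~5 combines these with Freedman theory. We prove
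Theorem~\ref{Main} in Section~6 and Theorem~\ref{approx} in Section~7.

\section{Isotropic handles}

Since $V$ deformation retracts to $H$, the form $\omega|V$ is exact. Our
induction must preserve a primitive on all of $V$. Thus, a {\em convex
pair} $(W,\lambda)$ will be a domain $W\subset V$ and a 1-form $\lambda$
on $V$, subject to the appropriate one of these conditions:
\begin{itemize}
\item[(a)] $d\lambda=\omega$, and the Liouville field $Z$ of $\lambda$
makes $W$ Weinstein.
\item[(b)] $d\lambda=\omega+dd^cu$ is K\"ahler, with $u$ compactly
supported in $V$. Near $W$ we have $\lambda=d^c\varphi$, and
$W=\{\varphi\le0\}$ is a regular sublevel set.
\end{itemize}
Symplectic and metric notions will refer to the current form $d\lambda$.
In case (b), $Z=\nabla\varphi$ near $W$. We may always alter $\lambda$ by
the differential of a function vanishing near $W$.

A {\em radial chart} at $p\notin W$ is a Darboux chart centered at $p$,
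with its form $\lambda_p=\frac12\sum(x_jdy_j-y_jdx_j)$. In case (b) we
also require $\lambda_p=d^c\varphi_p$ for a function $\varphi_p$ with a
nondegenerate minimum at $p$. Such charts exist. Choose a K\"ahler
potential $\varphi_p=|z|^2+O(|z|^3)$ in holomorphic coordinates. The
linear part of its Liouville field is half the identity, so the field is
smoothly linearizable by Sternberg's theorem. In linearizing coordinates
the symplectic form is homogeneous of degree 2, hence has constant
coefficients. In case (a) put $\varphi_p=|x|^2+|y|^2$. In either case we
can arrange $\lambda=\lambda_p$ near $p$, and then adjoining a small
sublevel set of $\varphi_p$ to $W$ gives a new convex pair. We call this
{\em adding a ball}.

\begin{prop}\label{attach}
Let $(W,\lambda)$ be a convex pair, and $L\subset V-\Int W$ an embedded
arc or compact Lagrangian surface, with $L\cap\partial W=\partial L$ and
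with $Z$ tangent to $L$ near $\partial L$. Suppose $\lambda|L=dF$, where
$F=0$ near $\partial L$. Then there is a convex pair $(W',\lambda')$ for
which $W'$ is the union of $W$ with an arbitrarily thin tubular
neighborhood of $L$, flared to meet $\partial W$ smoothly. In case
{\rm (a)}, $\lambda'=\lambda$ on $W$. In case {\rm (b)}, $W$ is a
sublevel set of a strictly psh function on $W'$.
\end{prop}

\noindent
Case (a) is Weinstein's handle construction \cite{W}. Case (b) is a
variant of Proposition~3.8 of \cite{CE2}, and its method goes back to
\cite{E} and \cite{DS}. We give proofs because we need $\lambda'$ to be
globally defined and $W'$ to equal $W$ away from $L$.

In both cases, alter $\lambda$ so that $\lambda|L=0$, and prolong $L$
slightly into $W$ by the flow. A {\em profile} of width $r_1$ is a smooth
function $k:(0,\infty)\to(-\infty,0]$ that vanishes for $r\ge r_1$, has
$k'>0$ on $(0,r_1)$, and tends to $-\infty$ at 0. The new domain will
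have the form
$$W_k=W\cup L\cup\{\varphi+k(r)\le0\},$$
where $r$ measures distance from $L$.

\begin{proof}[Proof in case {\rm (a)}]
Normalize the Morse function so that $\partial W=\{\varphi=0\}$, with
$Z\varphi=1$ nearby. Extend $\varphi|L$ to a Morse function on $L$ that
is positive off $W$. Extend $Z|L$ to a gradient-like field $v$ with small
linearizations at its zeros. Our model is $T^*L$, multiplied by $\C$ if
$L$ is an arc. Let $Z_v$ be the sum of the fiberwise Euler field of
$T^*L$, the cotangent lift of $v$, and the radial Liouville field of the
factor $\C$ if present. This is a Liouville field covering $v$. Pull
$\varphi$ back to the model. By the isotropic normal form of \cite{W}, a
neighborhood of $\partial L$ in $V$ is identified with one in the model,
matching Liouville fields and functions. The identification extends
symplectically along $L$. The resulting primitive near $W\cup L$ vanishes
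on $TL$, so it differs from $\lambda$ by the differential of a function
vanishing near $W$. Cutting off this function gives $\lambda'$.

Choose a fiber metric and set $r^2=e^{C\varphi}|\cdot|^2$. For large $C$
we have $Z_v(r^2)\ge cr^2$ with $c>0$. Near the zeros of $v$ this holds
because the linearizations are small, and elsewhere because
$v\varphi>0$. Hence $Z_v$ points out of $W_k$ for any narrow profile. It
is gradient-like for $\varphi+\beta(\varphi)r^2$, where $\beta\ge0$ is
nondecreasing, vanishes near $(-\infty,0]$, and is positive at the new
critical values.
\end{proof}

For case (b) we need a version of Eliashberg's handle shapes \cite{E}.
On a K\"ahler surface, write the Levi form as
$\Levi f(v)=\Hess f(v,v)+\Hess f(Jv,Jv)$.

\begin{lem}\label{shape}
Let $L$ be a properly embedded curve or Lagrangian surface in a K\"ahler
surface, with distance function $r$. Let $\varphi$ be strictly psh with
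$\nabla\varphi$ tangent to $L$, and let $N$ be compact. For each small
$r_1$ there is a profile $k$ of width $r_1$ such that
$\theta=\varphi+k(r)$ satisfies $\Levi\theta(v)>0$ for all $v\ne0$ over
$N-L$ with $d\theta(v)=d\theta(Jv)=0$. Moreover,
$\partial\theta/\partial r>0$ wherever $k(r)<-r_1$.
\end{lem}

\begin{proof}
Transport the tangent spaces $T$ of $L$ along normal geodesics. Let
$n=\nabla r$, and let $P$ be orthogonal projection onto
$(T\oplus\R n)^\perp$. Then $\Hess r(v,v)=|Pv|^2/r+O(|v|^2)$. Put $s=k'$,
which will be nonincreasing. For a unit vector $v$ as in the statement,
$s\,dr=-d\varphi$ on both $v$ and $Jv$. So there are constants $c,A>0$,
independent of $k$, with
\begin{equation}\label{levi}
\Levi\theta(v)\ge c+s\Bigl(\frac{|Pv|^2+|PJv|^2}{r}-A\Bigr)
-|s'|\min(1,A/s^2).
\end{equation}
Fix a positive $s_0<\min(1,\frac c{4A},\frac{cr_1}8)$.

We claim that $|Pv|^2+|PJv|^2$ has a lower bound $\kappa>0$ for all
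$s\ge s_0$ and all sufficiently small $r$. If not, then in the limit at a
point of $L$ we obtain a complex line $\ell\subset T\oplus\R n$
orthogonal to a vector $a+bn$ with $a\in T$ and $b>0$, namely the limit
of $\nabla\theta/|\nabla\theta|$. Choose a unit vector $t\in\ell\cap T$.
Since $T$ is isotropic, $Jt\perp T$, so $Jt=\pm n$. Then $\ell$ is not
orthogonal to $a+bn$, which proves the claim.

Choose $r_2<\min(\frac{r_1}2,\frac\kappa{2A})$ so small that, for
$r\le r_2$, the claim applies and
$|\partial\varphi/\partial r|<s_0$. On $[r_2,r_1]$ let $s$ fall from
$s_0$ to 0, with $|s'|\le c/2$. Then \eqref{levi} is positive there. On
$(0,r_2]$ it is positive provided that $s\ge s_0$ and
$|s'|\le\kappa s^3/(2Ar)$. For $w=s^{-2}$, this asks that $w\le s_0^{-2}$
and $0\le rw'\le\kappa/A$. Since $\int_0dr/r$ diverges, there is such a
$w$ equal to $r^2$ near 0 and to $s_0^{-2}$ near $r_2$. Then $k$ has a
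logarithmic pole at 0. Finally, $k\ge-r_1$ for $r\ge r_2$, and
$\partial\theta/\partial r>0$ for $r\le r_2$.
\end{proof}

We also use two facts about a compact set $S=K_0\cup M$, where
$\cl(S-K_0)$ is a smooth totally real submanifold, possibly with
boundary. Call a compact set {\em holomorphically convex} if it is so in
some Stein neighborhood. First, if $K_0$ and some compact neighborhood of
$K_0$ in $S$ are holomorphically convex, then so is $S$ (\cite{Fo},
Theorem~3.1). Second is the Mergelyan Theorem in the form of \cite{FFW},
Theorem~20: If $K_0$ and $S$ have Stein neighborhood bases, then a smooth
function on $S$ that is holomorphic near $K_0$ is a $C^m(S)$-limit, for
any $m$, of functions holomorphic near $S$.

\begin{proof}[Proof of Proposition~\ref{attach} in case {\rm (b)}]
Let $S=W\cup L$, and let $r$ be distance to the prolonged $L$. Extend
$\varphi$ so that it is positive on $L-W$ and its derivatives normal to
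$L$ vanish. Adding a large multiple of $r^2$, cut off near $W$, makes it
strictly psh on a compact neighborhood $N$ of $S$. We can assume
$\varphi>0$ on $N-W$. This function will give the last assertion of the
proposition.

{\em Step 1: the domains $W_k$.}
Apply Lemma~\ref{shape} on $N\cap\{\varphi\ge-\delta_0\}$ for a small
$\delta_0>0$. At each point of $\{\theta=0\}$, either
$\partial\theta/\partial r>0$ or $0\le\varphi\le r_1$. In the latter
region, $\varphi$ and $r$ are part of a product coordinate system near
$\partial L$, off $L$. So for small $r_1$, $W_k$ is a domain of the shape
required in the proposition. For large $C$, the function $e^{C\theta}$ is
strictly psh on the compact set $N\cap\{\theta\ge-\delta_0\}$. Choose
$0<b_0<1-e^{-C\delta_0}$ and a small $\eta>0$. A regularized maximum of
$e^{C\theta}-1$ and $\eta\varphi-b_0$ is then a strictly psh defining
function $\varphi_k$ for $W_k$, defined {\em on all of $N$}. In
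particular, $S=\bigcap W_k$ is holomorphically convex.

{\em Step 2: a Lagrangian surface through $L$.}
If $L$ is a surface, put $M=L$. If it is an arc, choose disjoint
Legendrian knots in $\partial W$ through its ends, and push them out by
$Z$ for a short time. Let $M\subset\Int N$ be the union of the resulting
annuli with a thin Lagrangian band along $L$. Since $\int_L\lambda=0$, we
can arrange $\lambda|M=0$. Choose $\delta>0$ so small that on
$\{\varphi\le5\delta\}$ we have $\lambda=d^c\varphi$ and $M$ is swept out
by the flow of a Legendrian link. Apply Lemma~\ref{shape} to $M$ on
$\{\delta\le\varphi\le4\delta\}$. The resulting functions
$\max(e^{C\theta},e^{2C\delta})$ are psh on $\{\varphi<4\delta\}$. As
$r_1\to0$, they show that
$\{\varphi\le2\delta\}\cup(M\cap\{\varphi\le3\delta\})$ is
holomorphically convex. Hence so is $S^+=\{\varphi\le2\delta\}\cup M$.

{\em Step 3: an auxiliary function.}
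There is a strictly psh function $\rho$ on $N$ such that $\rho\le0$ on
$S$, while on $\{\varphi\ge\delta/2\}$ it is positive off $L$ and equals
$r^2$ near $L$. To construct it, begin with
$\eta\gamma(\varphi)+\beta(\varphi)\tau$. Here $\tau$ equals $r^2$ near
$L$ and is positive elsewhere. The function $\gamma\le0$ equals
$t-\delta$ for $t\le\delta/4$ and vanishes for $t\ge\delta/2$, and
$\beta\ge0$ vanishes for $t\le\delta/8$ and equals 1 for $t\ge\delta/4$.
Since $L$ is totally real, for small $\eta$ this is strictly psh along
$S$, hence near some $W_k$. Now add a large multiple of a convex function
of $\varphi_k$ that vanishes on $W_k$ and is positive and strictly psh
elsewhere.

{\em Step 4: making the form vanish near $S$.}
Choose a convex function $\chi$, with $\chi'=0$ exactly on
$(-\infty,3\delta]$ and $\chi(t)=t$ for $t\ge4\delta$. Put
$\lambda_1=\lambda+d^c(\chi(\varphi)-\varphi)$. This equals
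$\chi'(\varphi)\lambda$ on $\{\varphi\le5\delta\}$, so it vanishes on
$\{\varphi\le3\delta\}$ and on $TM$. The form $d\lambda_1$ is positive
outside $\{\varphi\le3\delta\}$. Take a cutoff $\zeta$ supported in
$\Int N$ and equal to 1 near $\{\varphi\le4\delta\}\cup M$. Fix $\ep>0$
so that $d\lambda_1+\ep\,dd^c(\zeta\rho)$ is K\"ahler.

Solve $\bar\partial f=\lambda_1^{0,1}$ on a Stein neighborhood of $S^+$.
Then $f$ is holomorphic near $\{\varphi\le2\delta\}$. After subtracting a
Mergelyan approximant, we can assume $f$ is as small as we like in
$C^3(S^+)$, at the cost of shrinking its domain. Writing $f=a+ib$, we
have
$$\lambda_1=da+d^cb.$$
On $TM$ this gives $d^cb=-da$. Since $TV|M=TM\oplus JTM$, the whole 1-jet
of $b$ along $M$ is $C^2$-small. Using cutoffs and a tubular neighborhood
of $M$ fixed in advance, we obtain a $C^2$-small, compactly supported
function $e$ that equals $b$ on $\{\varphi\le\delta\}$ and has the same
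1-jet as $b$ along $M$. Put
$$\lambda_2=\lambda_1+d^c(\ep\zeta\rho-e),\qquad \psi=b-e+\ep\rho.$$
For small $e$, the form $d\lambda_2$ is K\"ahler, and
$\lambda_2=da+d^c\psi$ near $S^+$.

We have $\psi\le0$ on $S$, and $\psi>0$ on $\{\varphi=\delta\}-L$. Since
$b-e$ has zero 1-jet along $M$, its Hessian on $v+Jw$, for $v,w\in TM$,
is $\Levi(b-e)(w)\ge-\Levi e(w)$. For $e$ small compared with $\ep$, it
follows that $\psi\ge\ep r^2/2$ near $L\cap\{\varphi\ge\delta\}$. Thus,
for small $r_*$, the function $\psi$ has a lower bound $m>0$ on the
frontier of $G=\{\varphi\le\delta\}\cup\{r\le r_*\}$. Choose a convex
$\chi_2$ that is constant for $t\le m/4$ and equals $t$ for $t\ge m/2$.
Extend $\chi_2(\psi)-\psi$ from $G$ by zero, and add its $d^c$ to
$\lambda_2$. The result $\lambda_3$ equals $da$ on a neighborhood $G_0$
of $S$. Its differential is nonnegative everywhere and positive outside
$G$.

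{\em Step 5: conclusion.}
Choose any $W'=W_k\subset G_0$. For small $\ep'>0$, the form
$\lambda_3+\ep'd^c(\zeta\varphi_k)$ has K\"ahler differential, because
$\zeta\varphi_k$ is strictly psh near $G$. Subtracting the differential
of a cutoff of $a$, we obtain $\lambda'$ with
$\lambda'=d^c(\ep'\varphi_k)$ near $W'$.
\end{proof}

An {\em enlargement} of a convex pair will be the result of finitely many
additions of balls and applications of Proposition~\ref{attach}. We will
usually suppress $\lambda$ from the notation.

\section{Exact Lagrangian disks}

Immersed Lagrangian disks are plentiful, by the $h$-principle of Gromov
and Lees. The difficulty is that each double point has an {\em action},
the integral of $\lambda$ around a loop that changes sheets there. The
next stage of a Casson tower must fill this loop with another Lagrangian
disk, so we need every action to vanish. Eliashberg and Murphy
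\cite{EMu} adjust actions in higher dimensions by a process that
introduces many new double points. We will instead allow the disk one
singular point, and use it repeatedly to correct all of the actions.

A {\em conical Lagrangian} on $W$ is a map $f:\Sigma\to V-\Int W$ of a
compact, connected, oriented surface with connected boundary
$f^{-1}(\partial W)$. It is required to be tangent to $Z$ near the
boundary, and to be a Lagrangian embedding except over finitely many
interior points. Each of these is either a transverse double point or a
{\em cone point}. Near a cone point, $f$ parametrizes the cone, in a
radial chart, on a smoothly unknotted Legendrian knot. The {\em
smoothing} of $f$ replaces each such cone by a smooth unknotted disk. We
call $f$ {\em exact} if $f^*\lambda$ has a primitive that descends to
$f(\Sigma)$. For a disk, this just says that all actions vanish. Cone
points were used to build rationally convex disk bundles in \cite{NS}.
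Closed, exact examples of higher genus come from the caps of Lin
\cite{Li}; see \cite{DL}.

\begin{lem}\label{thicken}
If $f$ is an exact conical Lagrangian on $W$, then $W$ has an enlargement
$W\cup T$, where $T$ is a regular neighborhood of a smoothing of $f$ and
lies arbitrarily close to $f(\Sigma)$.
\end{lem}

\begin{proof}
In a radial chart at a double point, each sheet is the graph over its
tangent plane of the differential of a function vanishing to third order.
Cut these functions off near the origin. This makes the sheets planar by
a $C^1$-small change that preserves the actions. Now the surface is a
cone near each singular point $p$. There $\lambda-\lambda_p=dG_p$, and we
can choose $G_p$ to agree on the cone with the primitive $F$ of
$f^*\lambda$, normalized to vanish near $\partial\Sigma$. Subtract from
$\lambda$ the differential of a cutoff of $G_p$, and add a small ball at
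$p$. The new primitive vanishes near these balls, so
Proposition~\ref{attach} applies to the part of the surface outside them.
\end{proof}

The next lemma is built on the observation of Colin, Ferrand and Pushkar
\cite{CFP} that a stabilized Legendrian circle has a positive loop.
Dimitroglou Rizell \cite{DR} has used the same loop to construct exact
Lagrangians in symplectizations. What matters here is that we can run the
loop indefinitely while staying in a fixed compact set that misses a
second Lagrangian plane. Write points of $\C^2$ as $x+iy$, and let
$\lambda_0$ be the radial form.

\begin{lem}\label{spin}
There is a smoothly unknotted Legendrian knot $\Lambda$, of any
preassigned rotation number, whose cone $\Gamma\subset\C^2$ has these
properties.
\begin{itemize}
\item[(1)] $\Gamma$ coincides with $\R^2$ in $\{x_1>0\}$.
\item[(2)] Each neighborhood of 0 contains a compact set $Q$, disjoint
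from $i\R^2$, for which there is a Lagrangian isotopy $\Gamma_a$,
$a\in\R$, of $\Gamma=\Gamma_0$. It moves only an annulus, which stays in
$Q$. The integral of $\lambda_0$ along a path in $\Gamma_a$ from the
vertex across the annulus is $-a$.
\end{itemize}
\end{lem}

\begin{proof}
Each open ray in $\C^2-i\R^2$ meets the hypersurface $\{|x|=1\}$ once.
On it, write $x=(\cos\vartheta,\sin\vartheta)$ and
$y=p\,dx/d\vartheta+2zx$. Then $\lambda_0=dz-p\,d\vartheta$, so the
hypersurface is $J^1S^1$, with zero section its intersection with $\R^2$.

Draw a front that rises slowly, turns back at a cusp, retreats with a
steeper positive slope, and turns forward again at a second cusp, closing
up after one circuit of $S^1$. This is a stabilization of the zero
section lying in $\{p>0\}$. Further small stabilizations give a knot
$\Lambda'\subset\{p>0\}$ with any desired rotation number. It is
Legendrian isotopic to a knot $\Lambda$ made from the zero section by
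inserting zig-zags over $\{x_1<0\}$. This $\Lambda$ satisfies (1).

On $\{p>0\}$, the contact form $(dz-p\,d\vartheta)/p$ has the periodic
Reeb field $-\partial_\vartheta$. Carry it over by a contactomorphism of
$J^1S^1$ sending $\Lambda'$ to $\Lambda$. We obtain an open set
$O\supset\Lambda$ with a contact form $\alpha$ whose Reeb flow $R_t$ is
periodic. The open cone on $O$, with the form $\lambda_0$, is identified
with $((0,\infty)\times O,\,\varrho\alpha)$. Choose a bump function
$\beta(\varrho)$ of integral 1, supported in an interval $I$ close to 0,
and set
$$\Psi_a(\varrho,u)=(\varrho,R_{a\beta(\varrho)}u).$$
Then
$\Psi_a^*(\varrho\alpha)=\varrho\alpha+a\varrho\beta'(\varrho)\,d\varrho$.
So $\Psi_a$ is a symplectomorphism, and $\Gamma_a=\Psi_a(\Gamma)$ has the
required integral $a\int\varrho\beta'\,d\varrho=-a$. Take
$Q=I\times\bigcup_tR_t(\Lambda)$, which is compact by periodicity.
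\end{proof}

\begin{thm}\label{disk}
Let $(W,\lambda)$ be a convex pair. Let $D\subset V-\Int W$ be a smooth,
generically immersed disk, meeting $\partial W$ exactly in its Legendrian
boundary and tangent to $Z$ nearby. Then each neighborhood $O$ of $D$ in
$V-\Int W$ contains an exact conical Lagrangian disk that agrees with $D$
near the boundary and has at least three double points. Its smoothing is
smoothly isotopic in $O$, rel boundary, to a disk obtained from $D$ by
adding local kinks and performing finger moves.
\end{thm}

\begin{proof}
{\em Step 1: a Lagrangian disk.}
Isotope $D$ to agree with $\R^2$ in a radial chart at an embedded
interior point $q$. In a small ball $B$ about $q$, replace it by a cone
$\Gamma$ from Lemma~\ref{spin}, using a smooth isotopy of unknots to
interpolate just outside. The part outside $\Int B$ is an annulus $A$.
Near $\partial A$ it is Lagrangian, and $\lambda$ has a primitive on it
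there. So it lifts to a map into $(O\times\R,\,dz-\lambda)$ that is
Legendrian near $\partial A$.

The relative $h$-principle for Legendrian immersions (\cite{EMi},
Section~16.1) says that such a map is homotopic, rel a neighborhood of
the boundary, to a Legendrian immersion, provided that its differential
near the boundary extends to a fiberwise injective bundle map from $TA$
onto Lagrangian planes of the contact structure. The only obstruction
lies in $H^2(A,\partial A;\pi_1U(2))\cong\Z$. It is the difference of the
rotation numbers of the two boundary circles in a trivialization over
$D$, so a suitable choice of $\Lambda$ kills it. Keeping collars of
$\partial A$ fixed, apply the $h$-principle over $O-(W\cup B)$, project,
and perturb to general position. We obtain a conical Lagrangian disk $f$
with one cone point. Its smoothing $D'$ is homotopic to $D$ in $O$, rel
boundary.

{\em Step 2: its smooth type.}
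After adding local kinks to $D$, we can assume it is regularly homotopic
to $D'$ rel boundary. So the two are related by isotopies, finger moves
and inverse finger moves (\cite{FQ}, Section~1.6). Two families of finger
moves on the same disk can be performed simultaneously, since their arcs
can be made disjoint. By induction on the length of the homotopy, $D$ and
$D'$ therefore become isotopic after finger moves on each. We include two
extra moves to ensure at least three double points.

Any finger move on $D'$ can be realized on $f$. Push its arc off $B$. By
the isotropic neighborhood theorem, after an isotopy of the arc there is
a Darboux chart in which it is $i[0,1]\times\{0\}$, and the sheets at its
ends are $\R^2$ and $\{y_1=1,\ x_2=0\}$. Replace the first sheet by the
graph of $d(a(x_1)b(x_2))$. Here $b:\R\to[0,1]$ is a cutoff with small
support, equal to 1 near 0. The function $a$ is $C^0$-small with small
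support, and $a'$ takes values close to $[0,1]$ and crosses the level 1
exactly twice, transversely. The graph lies in the chart and is the
result of a finger move along the arc. Thus we can assume the smoothing
of $f$ has the required type.

{\em Step 3: the actions.}
It suffices to change the action of one double point $p$ by an arbitrary
amount, preserving the other actions, the isotopy type of the smoothing,
and the germ at $q$. Join $q$ to one preimage of $p$ by an embedded arc
in the disk that begins along the positive $x_1$-axis and avoids all
other preimages of double points. By Lemma~\ref{spin}(1) and the
Lagrangian neighborhood theorem, the germ of the chart at $q$ extends to
a Darboux chart on a box
$$\{-\ep<x_1<\ell+\ep,\ |x_2|<\ep,\ |y|<\ep\}$$
in which the image of $f$ consists of $\Gamma$ and the second sheet
$(\ell,0)+i\R^2$ through $p$.

We slide this sheet toward the vertex. Choose a function $G(y)$, with
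compact support in $\{|y|<\ep\}$ and equal to $y_1$ on some disk
$\{|y|\le\ep'\}$, such that
$$-\ep/\ell<\partial_1G\le1,\qquad|\partial_2G|<\ep/\ell.$$
(A $C^0$-small function of $y_1$ times a cutoff in $y_2$ will do.) For
$0\le t<\ell$, the Lagrangian sheet
$$P_t=\{x=(\ell,0)-t\nabla G(y)\}$$
lies in the part of the box where $x_1\ge\ell-t>0$. So it meets $\Gamma$
only at $(\ell-t,0)\in\R^2$, and transversely. Inside the ball of radius
$\ep'$ about $q$, it lies in the plane $(\ell-t,0)+i\R^2$.

Choose $Q$ in that ball, as in Lemma~\ref{spin}(2). Since $Q$ is compact
and misses $i\R^2$, we can fix $t$ so close to $\ell$ that $P_t$ misses
$Q$, and the double point lies between the vertex and the moving annulus.
Now replace $\Gamma$ by $\Gamma_a$. No double points are created or
destroyed in either deformation, so the smoothing changes by an isotopy.
Sliding the sheet does not affect the primitive of $f^*\lambda$ outside
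the box. Passing to $\Gamma_a$ shifts the primitive by $a$ on the inner
disk bounded by the annulus, relative to the part outside the annulus.
This inner disk contains one preimage of our double point and no preimage
of any other. A suitable $a$ therefore kills the given action and leaves
the rest alone.
\end{proof}

We will also need embedded surfaces. Ordinary Lagrangian surgery at a
double point respects orientations for only one of the two signs. A cone
point lets us treat both.

\begin{lem}\label{resolve}
A double point of an exact conical Lagrangian can be removed by replacing
the two sheets, in a small ball $B$, by an embedded annulus with one cone
point. The result is oriented and exact, and the complement of the
annulus in $B$ has cyclic fundamental group generated by a meridian.
\end{lem}

\begin{proof}
Flatten the sheets as in Lemma~\ref{thicken}. After a linear symplectic
change of the chart they are $\R^2$ and $i\R^2$. Their link is Legendrian
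isotopic to the standard unknot together with its Reeb push-off. The
front of this link has two crossings, and over its middle there are four
strands, belonging alternately to the two components. An inner strand
lies between two oppositely directed strands of the other component, so
it is antiparallel to one of them. Pinch this pair, replacing it by two
facing cusps. We obtain an oriented knot with a two-crossing diagram,
hence an unknot.

Legendrian isotopies and the reverse of a pinch are realized by exact
Lagrangian cobordisms in the symplectization, with primitive constant on
each whole end \cite{EHK}. Scale the resulting cobordism into $B$, and
cone off the unknot at its lower end. Exactness is preserved because the
double point had zero action. The smoothed annulus is built with one
minimum and one saddle, so one meridian generates the fundamental group
of its complement.
\end{proof}

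\section{Towers and shrinking}

We now turn to topology. Following \cite{G1}, we repeatedly trade a
topological 2-handle for one convex stage of a tower and some new
topological 2-handles. Following Freedman and Quinn \cite{FQ}, as in
\cite{G2}, we use stages of positive genus to control the boundary.

A {\em $j$-handle on $W$} is a set $h=c(D^j\times D^{4-j})$, where
$c:\R^j\times\R^{4-j}\to V$ is a topological embedding with
$c^{-1}(W)=\{|x|\ge1\}\times\R^{4-j}$ (empty for $j=0$). A 2-handle on
$W$ is a {\em cap}, and its {\em belt} is the solid torus
$c(D^2\times S^1)$. A {\em replacement} of $h$ consists of an enlargement
$W'$ of $W$, finitely many disjoint caps $h_i$ on $W'$, and a topological
ambient isotopy whose final map $\sigma$ satisfies
$$\sigma(W\cup h)=W'\cup\bigcup h_i\subset W\cup h.$$
It is understood that the isotopy can be supported in any preassigned
neighborhood of $h$. Since $W'-W\subset h$, caps on $W$ that miss $h$ are
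still caps on $W'$. So we can treat disjoint caps one at a time, and can
compose replacements. Fix a metric on $V$.

We rely on Quinn's Handle Straightening Theorem (\cite{Q}, 2.2.2), in the
form used in \cite{G1}. First isotope $c$ to be smooth near the attaching
sphere, by 3-dimensional smoothing theory. After a further isotopy, $c$
is a diffeomorphism near the core if $j\le1$. If $j=2$, it is a
diffeomorphism near a disk obtained from the core by finger moves. These
isotopies preserve $W$ and $h$.

\begin{lem}\label{low}
A 0- or 1-handle has a replacement with no caps. For any $\eta>0$, a cap
has a replacement whose caps have diameter less than $\eta$.
\end{lem}

\begin{proof}
For $j\le1$, smooth $c$ near the core. If $j=0$, add a ball at the
center. If $j=1$, make the core arc tangent to $Z$ near its ends. In a
Darboux chart where part of the arc is $t\mapsto(t,0)\in\C^2$, replace
this part by $(t,w(t))$, where $w$ is a small loop. This is a smooth
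isotopy, and by letting $w$ wind many times we can change $\int\lambda$
by any amount. Make the integral zero and apply
Proposition~\ref{attach}. In both cases the isotopy shrinks $h$ onto the
added set.

For a cap, shrink the second factor and finely subdivide the core. This
decomposes the thinner cap into very small 0-, 1- and 2-handles. Replace
the 0- and 1-handles in turn, carrying the remaining handles along.
\end{proof}

\begin{lem}\label{stage}
A cap $h$ has replacements of each of the following kinds. In both,
$\sigma(W)=W$ and the new caps miss $W$.
\begin{itemize}
\item[(1)] {\rm (Disk stage.)} $T=\cl(W'-W)$ is a kinky handle, and the
new caps are attached along its Casson framed link.
\item[(2)] {\rm (Surface stage.)} The preimages under $\sigma$ of the new
belts are tubular neighborhoods, in the belt of $h$, of the Bing doubles
of finitely many parallel copies of its core circle.
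\end{itemize}
\end{lem}

\begin{proof}
Apply Quinn's theorem to obtain a smooth immersed disk $D\subset h$, and
a neighborhood $O$ of $D$ on which $c^{-1}$ is a diffeomorphism. We can
assume $\partial D$ is Legendrian and $D$ is tangent to $Z$ nearby. Apply
Theorem~\ref{disk} in $O$. Under $c^{-1}$, the smoothing $D'$ of the
resulting disk is obtained from $D^2\times\{0\}$ by smooth isotopy, local
kinks and finger moves.

As in the proof of Theorem~5.2 of \cite{G1}, we can take all of these to
be standard local models. For this, note inductively that the complement
of the disk has fundamental group $\Z$, generated by a meridian. Any two
finger arcs are then homotopic, after turning an end around the disk, and
hence isotopic. In particular, $\pi_1(h-D')\cong\Z$. Each local model has
embedded 2-handles along its Casson framed link, and these complete a
regular neighborhood of $D'$ to a tubular neighborhood of the core, up to
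isotopy. Lemma~\ref{thicken} now gives (1).

For (2), remove all double points by Lemma~\ref{resolve}. This gives an
exact surface whose smoothing $\Sigma$ is embedded and has genus at least
3. Deleting small balls about the double points does not change
$\pi_1(h-D')$. By van Kampen's theorem, $\pi_1(h-\Sigma)$ is a quotient of
this group, so it is $\Z$ by homology. Conway and Powell (\cite{CP},
Theorem~1.2) prove that locally flat, oriented surfaces in $D^4$ of the
same genus $\ne1,2$, with group $\Z$ and with boundary the same knot of
Alexander polynomial one, are topologically isotopic rel boundary. So we
can reparametrize $h$ to make $\Sigma$ the core summed with standard
tori. By uniqueness of normal bundles (\cite{FQ}, Section~9.3), the
neighborhood $T$ given by Lemma~\ref{thicken} can be assumed standard as
well. Each torus has its standard pair of 2-handles. These complete $T$
to a tubular neighborhood of the core, and their belt circles form the
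Bing double of a parallel copy of the original belt circle (see
\cite{DET}).
\end{proof}

\begin{lem}\label{tower}
Let $h$ be a cap on $W$.
\begin{itemize}
\item[(1)] There is a replacement for which all $\sigma^{-1}(h_i)$ lie in
a preassigned neighborhood of the belt of $h$.
\item[(2)] There are a replacement with $W'=W$ and a single cap $h^*$,
and an enlargement $R$ of $W$, such that
$W\cup h^*\subset R\subset W\cup h$.
\end{itemize}
\end{lem}

\begin{proof}
Perform disk stages indefinitely. We obtain Casson towers
$T_1\subset T_2\subset\cdots\subset h$, with each $W\cup T_n$ an
enlargement of $W$, and with $\sigma_n(h)$ the union of $T_n$ and its
caps. The union of the towers, without its boundary apart from the open
attaching region, is a Casson handle $CH$. By Freedman's theorem
\cite{F}, it is homeomorphic to an open 2-handle. Its core $\Delta$ is
compact, so it has a neighborhood in some $T_n$. Stop at this stage.

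The disk $\Delta$ is unknotted in $\sigma_n(h)$, by the argument of
\cite{G1}. Any loop in $\sigma_n(h)-\Delta$ can be pushed off the caps
into $CH-\Delta$, whose fundamental group is $\Z$. So
$\pi_1(\sigma_n(h)-\Delta)\cong\Z$, and the genus zero case of the theorem
quoted from \cite{CP} applies. After precomposing $\sigma_n$ with an
isotopy of $h$ rel boundary, we can assume $\sigma_n^{-1}(\Delta)$ is the
core of $h$. The preimages of the caps are then compact sets missing both
the core and the attaching region. Pushing them radially toward the belt
gives (1). For (2), let $R=W\cup T_n$, and let $h^*\subset T_n$ be a thin
tubular neighborhood of $\Delta$.
\end{proof}

\begin{prop}\label{small}
For any $\eta>0$, a cap has a replacement for which every $h_i$ and every
$\sigma^{-1}(h_i)$ has diameter less than $\eta$.
\end{prop}

\begin{proof}
Perform surface stages indefinitely. The preimages of the belts form a
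nested sequence of ramified Bing doubles in the original belt. Such a
sequence shrinks (\cite{B}; see also \cite{DET}). That is, for some $n$
there is an isotopy of the original belt, rel boundary, after which all
components of the $n$th stage have diameter less than $\eta$. Stop at this
stage. Extend the isotopy over a bicollar of the belt, preserving $W$ and
$h$, and precompose $\sigma$ with its inverse. Now the belts have
preimages of diameter less than $\eta$.

Next apply Lemma~\ref{tower}(1) to each cap, with a small enough
neighborhood of its belt. Then the whole of each new cap has preimage of
diameter less than $\eta$. The same is true of a small neighborhood of
each cap. Apply Lemma~\ref{low} with supports in disjoint neighborhoods
of this kind. This makes the caps small and retains the bound on their
preimages.
\end{proof}

\section{Proof of Main Theorem~\ref{Main}}

List the handles of $H$ so that each follows all handles of lower index
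that it meets. Let $H_n$ be the union of the first $n$ of them, with
$H_n=H$ once the list is exhausted. Within the preassigned neighborhoods,
choose a locally finite family of open sets $O(h)\supset h$ with compact
closures in $V$, the closures being disjoint whenever the handles are.

We construct homeomorphisms $g_n$ of $V$ and convex pairs
$(W_n,\lambda_n)$, each an enlargement of the previous one, such that
$$Y_n=g_n(H_n)$$
is the union of $W_n$ with finitely many disjoint caps. Each cap and its
$g_n$-preimage will have diameter less than $2^{-n}$. Each cap will be
descended from a 2-handle $h$ of $H_n$, and will lie in $g_n(O(h))$.
Begin with $g_0$ the identity, $W_0$ empty, and any primitive of
$\omega|V$.

Given stage $n$, let $h$ be the next handle, if there is one. It misses
the 2-handles of $H_n$, so $g_n(h)$ is a handle on $W_n$. If its index is
0 or 1, replace it by Lemma~\ref{low}, with support in $g_n(O(h))$. If its
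index is 2, add it to the collection of caps. Now apply
Lemma~\ref{tower}(2) to all of the caps. Enlarging within one cap after
another, we obtain a single convex domain $R_{n+1}$ containing the
thinned caps. We record $R_{n+1}$, but continue the construction from the
convex pair that we had before forming it. Finally, apply
Proposition~\ref{small} to each thinned cap, and let $g_{n+1}$ be $g_n$
followed by all of these isotopies. Uniform continuity on compact sets
allows us to choose $\eta$ so that the new caps and their
$g_{n+1}$-preimages have diameter less than $2^{-n-1}$.

We support the isotopies for the caps in disjoint neighborhoods of them,
inside the appropriate sets $g_n(O(h))$. For a cap inherited from stage
$n$, we take the neighborhood so small that it and its $g_n$-preimage
still have diameter less than $2^{-n}$. Fix a 2-handle $h$ of $H$. For
large $n$, the set $g_n(O(h))$ is independent of $n$, and
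$$d(g_{n+1},g_n)<2^{-n}\ \text{ on }O(h),\qquad
d(g_{n+1}^{-1},g_n^{-1})<2^{-n}\ \text{ on }g_n(O(h)).$$
Outside these neighborhoods of the 2-handles, the sequence is locally
eventually constant. Thus $g_n$ and $g_n^{-1}$ converge locally
uniformly, and the limit $g$ is a homeomorphism. The isotopies have
equally small tracks, so their concatenation converges as well. Each
$g_n^{-1}g_{n+1}$ is a product of isotopies supported in sets $O(h)$.
Since those with disjoint supports commute, we can collect them by index.
This exhibits $g$ as a composite of three isotopies, as required.

Let $E$ be the set of points that lie in a cap at every sufficiently late
stage. New caps lie inside old ones, and the caps at each stage are
disjoint, with diameters tending to zero. Hence $E$ is closed and totally
disconnected. The belt of each cap at stage $n$ lies in $g_n(\partial H)$,
so $E\subset g(\partial H)$. A point outside $E$ has a neighborhood that
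eventually misses all caps and new handles. There, $Y_n$ is eventually
constant and equal to $W_n$, so it equals $g(H)$. This proves (iii), and
shows that $U=g(\Int H)$ is $\bigcup\Int W_n$. If $H$ is compact, then for
large $n$ we have
$$Y_{n+1}\subset R_{n+1}\subset Y_n.$$
So $g(H)=\bigcap Y_n=\bigcap R_n$, the intersections being taken over
large $n$. This proves (ii).

It remains to identify the structure on $U$. In case (b), the last
sentence of Proposition~\ref{attach} shows that each Stein surface
$\Int W_n$ is Runge in the next. An increasing union with this property
is Stein. In case (a), $\lambda_{n+1}=\lambda_n$ on $W_n$, so the
Liouville fields fit together to give a field $Z$ on $U$. Let $W_n^-$ be
the image of $W_n$ under the backward flow for time $1/n$. Then
$W_n^-\subset\Int W_{n+1}^-$, and these domains exhaust $U$. On each
cobordism $W_{n+1}^--\Int W_n^-$, the field $Z$ enters along the lower
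boundary, leaves along the upper one, and is gradient-like for a Morse
function. Modify these functions in collars so that the boundaries are
level sets, then rescale them and join them together (cf.\ \cite{CE1},
Chapter~11). We obtain a proper Morse function $U\to[0,\infty)$ for which
$Z$ is gradient-like. This completes the proof of (i).\qed

\section{Further observations}

Every tubular neighborhood in the construction could be taken arbitrarily
thin, and every ball arbitrarily small. This freedom lets us carry
holomorphic functions along, which is how we prove Theorem~\ref{approx}.

Let $K\subset\C^2$ be tame and finite, and fix $\eta>0$. Choose a compact,
collared $H$ with small handles, whose interior is a thin thickening of
$K$. Run the construction of Section~6 in case (b), stopping at a domain
$R=R_n$ formed after all handles have been introduced. This domain is
reached from the empty set by finitely many additions of balls and
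applications of Proposition~\ref{attach}. We maintain a holomorphic map
$\Phi$ to $\C^2$, defined near the current domain $W$, with
$$|\Phi(z)-\bar z|<\eta\quad\text{on }W.$$
On a sufficiently small new ball, take $\Phi$ to be constant. Before
attaching an arc or surface $L$, extend $\Phi$ smoothly over $L$ by a
partition of unity, retaining the inequality. The set $W\cup L$ is
holomorphically convex by Step~1 in Section~3, so the Mergelyan Theorem
gives a holomorphic map near it satisfying the same inequality. Then
choose $W'$ thin enough that the inequality holds on $W'$. In the end, a
small isotopy has moved $K$ into the interior of a rationally convex
domain $R$. By the Oka--Weil Theorem, $\bar z$ is within $\eta$ on $R$ of
a rational map with no poles there.

Now repeat with $\eta=1/m$ for $m=1,2,\dots$, supporting each isotopy in
the interiors of all the earlier domains $R$. Choose each isotopy so
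small that the composites and their inverses both converge uniformly.
The limit is an arbitrarily small ambient isotopy, and the final position
$K'$ of $K$ lies in all of the domains. So $\bar z_1$ and $\bar z_2$ are
uniform limits on $K'$ of rational functions with poles off $K'$. By the
Stone--Weierstrass Theorem, so is every continuous function. The rational
hull of $K'$ is the maximal ideal space of this algebra of limits, so it
equals $K'$. This proves Theorem~\ref{approx}.

One cannot replace rational convexity by polynomial convexity in these
results. A polynomially convex compact set in $\C^2$ has vanishing second
\v Cech cohomology, which already excludes the 2-sphere. For $n\ge3$,
Cieliebak and Eliashberg \cite{CE2} show that a homological condition is
the only additional obstruction for domains in $\C^n$. Their argument
extends the convex structure over the complement of the domain. Our
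construction takes place inside $V$ and provides no such extension, and
we do not know which 2-handlebodies in $\C^2$ are topologically isotopic
to polynomially convex ones.

\begin{thebibliography}{FFW}

\bibitem[B]{B} R.~H. Bing, {\em A homeomorphism between the 3-sphere and
the sum of two solid horned spheres}, Ann. of Math. {\bf 56} (1952).

\bibitem[CE1]{CE1} K. Cieliebak and Y. Eliashberg, {\em From Stein to
Weinstein and Back}, Amer. Math. Soc. Colloq. Publ. {\bf 59}, 2012.

\bibitem[CE2]{CE2} K. Cieliebak and Y. Eliashberg, {\em The topology of
rationally and polynomially convex domains}, Invent. Math. {\bf 199}
(2015); arXiv:1305.1614.

\bibitem[CFP]{CFP} V. Colin, E. Ferrand and P. Pushkar, {\em Positive
isotopies of Legendrian submanifolds and applications}, Int. Math. Res.
Not. (2017).

\bibitem[CP]{CP} A. Conway and M. Powell, {\em Embedded surfaces with
infinite cyclic knot group}, Geom. Topol. {\bf 27} (2023);
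arXiv:2009.13461.

\bibitem[DET]{DET} S. Behrens, B. Kalm\'ar, M.~H. Kim, M. Powell and
A. Ray (eds.), {\em The Disc Embedding Theorem}, Oxford Univ. Press, 2021.

\bibitem[DL]{DL} G. Dimitroglou Rizell and M.~G. Lawrence, {\em Rationally
convex surfaces with hyperbolic complex tangencies}, arXiv:2502.03357.

\bibitem[DR]{DR} G. Dimitroglou Rizell, {\em Exact Lagrangians in
four-dimensional symplectisations}, arXiv:2302.02749.

\bibitem[DS]{DS} J. Duval and N. Sibony, {\em Polynomial convexity,
rational convexity, and currents}, Duke Math. J. {\bf 79} (1995).

\bibitem[E]{E} Y. Eliashberg, {\em Topological characterization of Stein
manifolds of dimension $>2$}, Internat. J. Math. {\bf 1} (1990).

\bibitem[EHK]{EHK} T. Ekholm, K. Honda and T. K\'alm\'an, {\em Legendrian
knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. {\bf 18}
(2016).

\bibitem[EMi]{EMi} Y. Eliashberg and N. Mishachev, {\em Introduction to
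the $h$-Principle}, Grad. Stud. Math. {\bf 48}, Amer. Math. Soc., 2002.

\bibitem[EMu]{EMu} Y. Eliashberg and E. Murphy, {\em Lagrangian caps},
Geom. Funct. Anal. {\bf 23} (2013); arXiv:1303.0586.

\bibitem[F]{F} M. Freedman, {\em The topology of four-dimensional
manifolds}, J. Differential Geom. {\bf 17} (1982).

\bibitem[FFW]{FFW} J.~E. Forn\ae ss, F. Forstneri\v c and E.~F. Wold,
{\em Holomorphic approximation: the legacy of Weierstrass, Runge,
Oka--Weil, and Mergelyan}, in Advancements in Complex Analysis, Springer,
2020; arXiv:1802.03924.

\bibitem[Fo]{Fo} F. Forstneri\v c, {\em Holomorphic submersions from Stein
manifolds}, Ann. Inst. Fourier {\bf 54} (2004); arXiv:math/0309093.

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, {\em Topology of 4-Manifolds},
Princeton Univ. Press, 1990.

\bibitem[G1]{G1} R.~E. Gompf, {\em Stein surfaces as open subsets of
$\C^2$}, J. Symplectic Geom. {\bf 3} (2005), 565--587.

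\bibitem[G2]{G2} R.~E. Gompf, {\em Creating Stein surfaces by topological
isotopy}, J. Differential Geom. {\bf 125} (2023); arXiv:2002.02042.

\bibitem[Li]{Li} F. Lin, {\em Exact Lagrangian caps of Legendrian knots},
J. Symplectic Geom. {\bf 14} (2016); arXiv:1309.5101.

\bibitem[LM]{LM} P. Lisca and G. Mati\'c, {\em Tight contact structures
and Seiberg--Witten invariants}, Invent. Math. {\bf 129} (1997).

\bibitem[MT]{MT} T.~E. Mark and B. Tosun, {\em On contact type
hypersurfaces in 4-space}, Invent. Math. {\bf 228} (2022);
arXiv:2008.02755.

\bibitem[N]{N} S. Nemirovski, {\em Finite unions of balls in $\C^n$ are
rationally convex}, Russian Math. Surveys {\bf 63} (2008).

\bibitem[NRS]{NRS} S. Nemirovski, J. Reppekus and N. Shcherbina,
{\em Hulls and boundaries}, arXiv:2605.25800.

\bibitem[NS]{NS} S. Nemirovski and K. Siegel, {\em Rationally convex
domains and singular Lagrangian surfaces in $\C^2$}, Invent. Math.
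{\bf 203} (2016); arXiv:1410.4652.

\bibitem[Q]{Q} F. Quinn, {\em Ends of maps. III: Dimensions 4 and 5},
J. Differential Geom. {\bf 17} (1982).

\bibitem[SS]{SS} R. Shafikov and A. Sukhov, {\em Rational approximation
and Lagrangian inclusions}, Enseign. Math. {\bf 62} (2016), 487--499.

\bibitem[W]{W} A. Weinstein, {\em Contact surgery and symplectic
handlebodies}, Hokkaido Math. J. {\bf 20} (1991).

\end{thebibliography}
\end{document}
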